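\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sb}{\mathcal{S}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\slope}{sl}

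\begin{document}
\title[Seiberg-Witten Invariants of Homology Tori]{Topological Invariance of the Seiberg-Witten Invariants of Homology $4$-Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every smooth structure on the $4$-torus has the same Seiberg-Witten invariants as the standard one. More generally, homeomorphic spin homology $4$-tori of non-zero determinant have the same Seiberg-Witten invariants, except possibly when their basic classes span complementary Lagrangian subspaces. In particular the Seiberg-Witten polynomial of a homology $T^2\times D^2$ is a topological invariant. The proof uses $PU(N)$ monopoles of large rank to relate the invariants to almost flat connections.
\end{abstract}
\maketitle

\section{Introduction}

In dimension three the Seiberg-Witten equations compute classical invariants: the Casson invariant of a homology sphere \cite{Lim}, and the Alexander polynomial when $b_1>0$ \cite{MT}. The $4$-manifolds closest to this situation are those with zero Euler characteristic and signature. Mrowka-Ruberman-Saveliev \cite{MRS} defined a Casson-type invariant for a homology $S^1\times S^3$. Ma \cite{Ma} proved that it is additive under fiber sums, including a sum along tori in which two homology $T^2\times D^2$'s are glued together. A main reason for computing such invariants is that they might distinguish an exotic $S^1\times S^3$, $T^2\times D^2$ or $T^4$.

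For homology $4$-tori several constraints are known. Ruberman-Strle \cite{RSt} determined the invariant of the spin structure modulo $2$; see also \cite{Ba}, and \cite{RS} for the instanton counterpart. Lin and Miller Eismeier \cite{LM} determined the sum of all the invariants when there is a smooth non-separating $3$-torus. These results leave open whether a homotopy torus can have a non-zero basic class. We show that it cannot.

\begin{thm}\label{main1}
Let $X$ be a closed smooth $4$-manifold homotopy equivalent to $T^4$. Then the Seiberg-Witten invariant of $X$ is $\pm1$ on the spin$^c$ structure with $c_1=0$, and vanishes on all others.
\end{thm}

More generally, let $X$ be a closed oriented smooth spin $4$-manifold with the integral homology of $T^4$. Its \emph{determinant} is the value on $[X]$ of the cup product of a basis of $H^1(X;\Z)$. We label the spin$^c$ structure with $c_1=2x$ by $x\in H^2(X;\Z)$. We call $x$ \emph{basic} if its Seiberg-Witten invariant, with insertions from $H_0$ and $H_1$ allowed, is non-zero. Let $B(X)\subset H^2(X;\Q)\cong\Q^6$ be the span of the basic classes.

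\begin{thm}\label{main2}
If $X$ is a spin homology $4$-torus of non-zero determinant, then the intersection form vanishes on $B(X)$.
\end{thm}

Thus $\dim B(X)\le 3$, and all the information is contained in the integers $\SW_X(x)$ with $x^2=0$.

\begin{thm}\label{main3}
Let $f:X\to X'$ be an orientation-preserving homeomorphism of spin homology $4$-tori of non-zero determinant. Suppose that $B(X)+f^*B(X')\ne H^2(X;\Q)$. Then $\SW_X(f^*x)=\SW_{X'}(x)$ for all $x$, up to one overall sign.
\end{thm}

The hypothesis holds whenever one of $B(X)$, $B(X')$ has dimension at most $2$. This covers $T^4$, its knot surgeries along one torus, and the closed manifolds that carry the invariants of a homology $T^2\times D^2$. We do not know whether the hypothesis can be dropped. In the product case $X'=S^1\times Y$, the theorem extends the Meng-Taubes formula to the other smooth structures on $X'$. A homology equivalence would not suffice in place of $f$, as knot surgery on $T^4$ shows. We make no claim about whether an exotic $T^4$ exists.

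The proof belongs to the monopole cobordism program of Pidstrigach-Tyurin \cite{PT}, Okonek-Teleman \cite{OT} and Feehan-Leness \cite{FL}. Its higher rank form is due to Zentner \cite{Z1,Z2}, with counterparts in physics \cite{MM} and algebraic geometry \cite{Mo}. The usual obstacle is the contribution of abelian monopoles in the lower Uhlenbeck strata. We avoid it by letting the rank $N$ tend to infinity with instanton number $O(1/N)$. Then all basic classes appear in the top stratum, and no gluing theorem for monopoles is needed. The instantons that occur are almost flat, and we show that their invariants are topological, in the spirit of \cite{CGM,HS}.

Two further ideas are borrowed. The instanton invariants and the use of holonomy perturbations come from Kronheimer \cite{K}. The idea of constraining basic classes by a rank two equation with two spinors, which we use for Theorem \ref{main2}, comes from the recent work \cite{ST} on the simple type conjecture. No result of \cite{ST} is assumed.

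Section \ref{pre} fixes notation. Section \ref{loc} proves a localization formula for two systems of non-abelian monopoles, and Section \ref{orth} applies it in rank two to prove Theorem \ref{main2}. Section \ref{inst} compares the instanton invariants of homeomorphic manifolds. Section \ref{large} applies the formula in large rank to prove Theorems \ref{main3} and \ref{main1}. Section \ref{app} gives examples.

\section{Preliminaries}\label{pre}

\subsection{Homology Tori}
From now on $X$ is a spin homology $4$-torus of non-zero determinant. Its intersection form is even and unimodular of signature $(3,3)$. The cup product $\Lambda^2H^1\to H^2$ is an isomorphism over $\Q$, and over $\Z/p$ for every prime $p$ not dividing the determinant. A class is \emph{null} if its square is zero; null classes correspond to decomposable bivectors. The directions of primitive integral null classes are dense in the real null cone.

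Fix a spin structure, with spinor bundles $S^\pm$. For a family $\mathbb V$ of Hermitian bundles with connection, the index theorem gives
\begin{equation}\label{index}
\ch\ind D_{\mathbb V}=\int_X\ch\mathbb V,\qquad \ch\ind(d^*+d^+)_{\mathbb V}=-2\int_X\ch\mathbb V .
\end{equation}
A metric is \emph{generic} if no non-zero rational class is anti-self-dual. Since $b^+=3$, such metrics are dense, and any two are joined by a path of them \cite[\S4.3]{DK}. We use only generic metrics.

Homology has rational coefficients unless otherwise stated. A Fredholm section with compact zero set $M$ and oriented determinant line has a fundamental class $[M]$, invariant under compact homotopies \cite{Br}. This class can be computed in a finite-dimensional reduction near $M$, which may be chosen equivariant for a compact symmetry group. The determinant lines below are orientable by \cite{D,K}.

\subsection{Seiberg-Witten Invariants}
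For a line bundle $L$ with $c_1(L)=x$, the Seiberg-Witten moduli space $M_x$ of $S^\pm\otimes L$ has dimension $x^2$. It lies in the space of irreducible configurations, which has the homotopy type of $T^4\times\C P^\infty$. The class $x$ is basic exactly when $[M_x]\ne0$. The set $\Sb$ of basic classes is finite, and $\Sb=-\Sb$. When $x^2=0$, the class $[M_x]$ is the integer $\SW_X(x)$.

\subsection{Instanton Invariants}
For a Hermitian bundle $E$ of rank $n$ put
\[
\slope(E)=c_1(E)/n,\qquad \kappa(E)=c_1(E)^2/2n-\ch_2(E).
\]
We call $E$ \emph{coprime} if $r\slope(E)$ is not integral for $0<r<n$. Let $M(E)$ be the space of projectively anti-self-dual connections with fixed determinant, modulo gauge transformations of determinant one. It has expected dimension $4n\kappa(E)$, and is empty if $\kappa(E)<0$.

Parallel summands of such a connection have equal slopes, because the metric is generic. So if $E$ is coprime and $\kappa(E)<1$, then $M(E)$ is compact and irreducible, and $[M(E)]$ is independent of the metric. Let $\mathbb E$ be the universal bundle, which exists rationally, normalized so that its determinant is pulled back from $X$. A \emph{tautological class} is a polynomial in the classes $\ch_j(\mathbb E)/h$ with $h\in H_*(X)$.

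\section{Localizing Non-Abelian Monopoles}\label{loc}

\subsection{The Equations}
We regard curvature as Hermitian-valued, so that $[\tr F_A]=2\pi c_1(E)$. The Weitzenb\"ock formula reads $D_A^*D_A=\nabla_A^*\nabla_A+s/4+\rho(F_A^+)$. We scale the norm on $\Lambda^+$ so that $\rho(\omega)$ has eigenvalues $\pm|\omega|$. We consider two systems.

\begin{enumerate}
\item[(I)] $E$ is coprime of rank $N=p+1$, with $p$ an odd prime. The connection on $\det E$ is fixed, with harmonic curvature, and gauge transformations have determinant one. The bundle $\g$ consists of traceless Hermitian endomorphisms. There is one spinor $\Phi=\Phi_1$, with values in $S^+\otimes R_1$, where $R_1=E$.
\item[(II)] $E$ has rank two and $c_1(E)\not\equiv0\bmod 2$. All unitary connections and gauge transformations are allowed, and $\g$ consists of all Hermitian endomorphisms. There are two spinors $\Phi=(\Phi_1,\Phi_2)$, with values in $S^+\otimes R_j$. Here $R_1=E$ and $R_2=E\otimes(\det E)^{-2}\otimes T$, for a fixed line bundle $T$ with connection.
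\end{enumerate}

Define $\mu(\Phi)\in\Lambda^+\otimes\g$ by $\langle\mu(\Phi),\omega\otimes h\rangle=\langle(\rho(\omega)\otimes h)\Phi,\Phi\rangle$, where $h$ acts on $R_j$ through the given representation. The equations are
\begin{equation}\label{eq}
D_A\Phi=\p'(A,\Phi),\qquad \pi_\g F_A^+=\mu(\Phi)+\zeta\cdot1+\p''(A,\Phi),
\end{equation}
where $\p=(\p',\p'')$ is a perturbation. In (I) we take $\zeta=0$. In (II), $\zeta$ is a harmonic self-dual form such that $\zeta/2\pi$ is not the self-dual part of a rational class. Configurations are of class $L^q_1$ for a fixed $q>4$. The circle acts by rotating the last spinor. We write $2\D$ for the expected dimension.

\begin{lem}\label{proper}
In both systems $|\mu(\Phi)|\ge c|\Phi|^2$ for some $c>0$.
\end{lem}

\begin{proof}
Let $\hat\mu$ be the same map for one spinor in $S^+\otimes E$, with all Hermitian $h$ allowed. In terms of $\varrho=\tr_E(\Phi\Phi^*)\in\End S^+$ we have $|\hat\mu|^2=2(\tr\varrho)^2-\tr\varrho^2$ and $|\tr\hat\mu|^2=2\tr\varrho^2-(\tr\varrho)^2$. Hence in (I)
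\begin{equation}\label{muineq}
|\tr\hat\mu|\le|\Phi|^2,\qquad |\mu|^2\ge(1-1/N)|\Phi|^4 .
\end{equation}

In (II) we have $\mu=\hat\mu_1+\hat\mu_2-2(\tr\hat\mu_2)1$. By homogeneity it suffices to show that $\mu=0$ implies $\Phi=0$. Choose a basis of $S^+$ in which $\Phi_j=(\alpha_j,\beta_j)$ satisfies $\alpha_2\perp\beta_2$ and $\tau=|\alpha_2|^2-|\beta_2|^2\ge0$. For the $2\times2$ matrices $\alpha=(\alpha_1,\alpha_2)$ and $\beta=(\beta_1,\beta_2)$, the equation $\mu=0$ says
\[
\alpha\beta^*=0,\qquad\alpha\alpha^*-\beta\beta^*=2\tau .
\]
If $\tau>0$, then $\alpha$ is invertible, so $\beta=0$ and $\tau=|\alpha_2|^2=2\tau$, which is absurd. If $\tau=0$, then $\alpha$ and $\beta$ have the same image, and it has dimension at most one. Also $\tr\hat\mu_j=0$ for both $j$, so $\alpha_j$ and $\beta_j$ are orthogonal and of equal length. Hence they vanish.
\end{proof}

\subsection{Perturbations}
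Let $E_j\subset E$ be the smallest $A$-parallel subbundle in which $\Phi_j$ takes its values, up to the twisting line bundle. In (I) we also write $E_\Phi$ for $E_1$. For $\psi\in R_j$, define $\nu_j(\psi)\in\g$ by $\langle\nu_j(\psi),h\rangle=\langle h\psi,\psi\rangle$.

Consider broken geodesics with vertices $y_0,\dots,y_n$, consecutive vertices being closer than the injectivity radius. Let $k(y_0,\dots,y_n)\in\Hom(S^+_{y_n},V_{y_0})$ be smooth and compactly supported, where $V$ is $S^-$ or $\C$. Put
\[
\Psi_{k,j}(y_0)=\int (k\otimes\Hol_A)\,\Phi_j(y_n)\,dy_1\cdots dy_n .
\]
For $V=\C$ these sections span the twisted bundle $E_j$ at every point. Write $w=(1+\|\Phi\|_{L^2}^2)^{-1}$. The \emph{elementary perturbations} are:
\begin{itemize}
\item in the $j$-th Dirac equation, $\Psi_{k,j}$ and $w\,\Psi_{l,i}\Psi_{l,i}^*\Psi_{k,j}$, where $k$ has $V=S^-$ and $l$ has $V=\C$;
\item in the curvature equation, $w\,\eta\otimes\nu_i(\Psi_{l,i})$, where $\eta\in\Omega^+(X)$.
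\end{itemize}

We call a perturbation \emph{admissible} if it is smooth and equivariant, has compact derivative, and has the following properties.
\begin{enumerate}
\item[(a)] $|\p'|\le C\|\Phi\|_{L^2}$ and $|\p''|\le C$ pointwise.
\item[(b)] It is defined on all bundles with the same rank and $c_1$ as $E$. Under Uhlenbeck convergence it converges pointwise away from the bubble points.
\item[(c)] $\p''$ takes values in $\Lambda^+$ tensored with the span of the $\nu_j(E_j)$. In (I), if $E_\Phi$ is a line, then $\p$ depends only on the restriction of $(A,\Phi)$ to that line.
\end{enumerate}
Elementary perturbations are admissible. For (b), note that almost every broken geodesic starting outside a finite set avoids that set, and use dominated convergence.

Choose a countable dense family of elementary perturbations. Let $\mathcal P$ be a Banach space of their sums, with coefficients decreasing fast enough that the sums are admissible and solutions are smooth. Multiplying the kernels by functions of $y_0$ shows that the values of $\mathcal P$ are dense in the target of \eqref{eq} whenever all $\Phi_j\ne0$ and some $E_j=E$. We call such configurations \emph{free}. On their gauge equivalence classes the circle acts freely, after dividing by $\Z/N$ in (I).

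The same density holds for the equation with one spinor deleted, if the remaining spinor generates $E$. It also holds for the abelian equations below. So the Sard-Smale theorem makes all these loci regular for generic elements of $\mathcal P$, also in finite-dimensional families.

\subsection{Compactness and Fixed Points}
Consider a smooth family of admissible perturbations parametrized by $P=\R^m$. Let $\M_\ell$ be the parametrized moduli space on the bundle with $\kappa=\kappa(E)-\ell$ and the same $c_1$. We call $\ell$ the \emph{level}.

\begin{lem}\label{compact}
The set $\bar\M=\bigsqcup_{\ell\ge0}\M_\ell$ has a metrizable topology in which the projection $\pi:\bar\M\to P$ is proper. Each $\M_\ell$ is a subspace, and the unions $\bigsqcup_{\ell\ge\ell_0}\M_\ell$ are closed. The expected dimension drops by at least $4$ at each level.
\end{lem}

\begin{proof}
The Weitzenb\"ock formula, Lemma \ref{proper} and (a) bound $\Phi$ in $L^4$ and $\nabla_A\Phi$ in $L^2$. Pairing the Weitzenb\"ock formula with $|\Phi|^{2r}\Phi$ gives
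\[
\int|\Phi|^{2r}\bigl(|\nabla_A\Phi|^2+c^2|\Phi|^4\bigr)\le C_r\int|\Phi|^{2r}\bigl(|\nabla_A\Phi|+|\Phi|^2\bigr).
\]
So $\Phi$ and $F_A^+$ are bounded in every $L^r$, and $F_A$ is bounded in $L^2$ by the Chern-Weil formula.

By Uhlenbeck's theorems \cite{U1,U2}, applied as in \cite[\S3]{K}, any sequence of solutions over a compact subset of $P$ has a subsequence converging away from finitely many points. The limit extends over those points, and solves \eqref{eq} by (b). Only $F_A^-$ can concentrate. So the level of the limit is at least that of the sequence, with equality only if the convergence is strong.

We forget the positions of the bubbles. To get a topology, take invariant polynomials in the $\Psi_{k,j}(y)$ and in similarly averaged holonomies around loops at $y$, and integrate them against functions of $y$. Countably many of these functions, together with $\pi$, separate the points of $\bar\M$, and they are continuous under Uhlenbeck convergence. The topology they induce has the stated properties. By \eqref{index}, the drop in dimension is $4N-2$ in (I) and $4$ in (II).
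\end{proof}

\begin{lem}\label{pieces}
The non-free points of $\bar\M$ form a locally finite disjoint union of the following closed sets, called \emph{pieces}.

In \textup{(I)} the pieces are $F_{\rm asd}=\{\Phi=0\}$ and, for each $\sigma\in H^2(X;\Q)$, the set $F_\sigma$ where $0\ne E_\Phi\ne E$ and $\slope(E_\Phi^\perp)=\sigma$.

In \textup{(II)} the pieces are the sets $\{\Phi_j=0\}$, on which the other spinor generates $E$, and the sets where $E_1,E_2$ are lines of prescribed Chern classes that are either orthogonal or equal.
\end{lem}

\begin{proof}
Parallel subbundles converge under Uhlenbeck convergence, and their first Chern classes are eventually constant.

In (I) the bundle $E_\Phi^\perp$ is projectively anti-self-dual by (c). It may grow in a limit, but its slope does not change, since the metric is generic. It cannot become all of $E$, since $E$ is coprime.

In (II), suppose that one spinor vanishes and the other generates at most a line. Then $A$ is reducible. By (c), the component of the curvature equation orthogonal to the weight of the remaining spinor involves only $\zeta$. No weight of $R_1$ or $R_2$ is proportional to $(1,1)$, so this contradicts the choice of $\zeta$. Finally, two parallel lines that are neither equal nor orthogonal would force $c_1(E)\equiv0\bmod2$.
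\end{proof}

We call a piece \emph{abelian} if the $E_j$ are lines at all of its points, for every perturbation. In (II) such a piece is a moduli space of $U(1)^2$ monopoles. In (I) it maps continuously to a Seiberg-Witten moduli space, by restriction to $E_\Phi$. In both cases we speak of its \emph{abelian moduli space}. This space is compact for each perturbation and contains no reducibles, so its fundamental class does not depend on the perturbation.

\begin{dfn}
A piece is \emph{negligible} if it is empty for some admissible perturbation, or if it is abelian and its abelian moduli space has zero fundamental class.
\end{dfn}

\subsection{The Localization Formula}
Let $t$ be the generator of $H^2(BS^1)$. For a piece in level $0$ with finite gauge stabilizers, let $\nu$ be the moving part of the deformation complex. Integrals over such a piece include the usual factor of one over the order of the stabilizer.

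\begin{prop}\label{localize}
Suppose that the non-negligible pieces $F_1,\dots,F_s$ lie in level $0$ and have finite gauge stabilizers, for every admissible perturbation. Let $z$ be a cohomology class of even degree less than $2\D$, defined for every family on the orbit space of the complement of the negligible pieces. Then, with $t=1$,
\[
\sum_{i=1}^s\int_{[F_i]}\frac{z}{e(\nu_i)}=0 .
\]
\end{prop}

\begin{proof}
We use Alexander-Spanier cohomology with compact supports. Let $\tau$ generate $H_c^m(P)$.

\emph{Step 1. There is a family in which the free points of all levels are regular and $\pi^*\tau$ vanishes on every negligible piece.}

Start from a generic $\p_0\in\mathcal P$. Only finitely many pieces are non-empty for $\p_0$. If a piece is empty over some point of $P$, then $\pi^*\tau$ vanishes on it, because $\tau$ can be supported near that point. So for a piece that is empty for $\p_1$, it suffices to include the direction $\p_1-\p_0$ in the family.

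Now take an abelian piece whose abelian moduli space $M$, regular for $\p_0$, has zero fundamental class. There is a compact polyhedron $Q\supset M$ in which $[M]=0$, with a map to the smooth irreducible abelian configurations extending the inclusion of $M$. We embed $Q$ in some $\R^{m'}$, and take the map to be smooth on a neighborhood.

For each $y$ in this neighborhood there is a finite sum $\mathfrak r(y)$ of elementary perturbations such that the configuration $y$ solves the equations perturbed by $\p_0+\mathfrak r(y)$. Indeed, a prescribed error $\psi$ in the Dirac equation for a spinor $\phi\ne0$ is produced by the gauge invariant kernel
\[
k=\chi\cdot\psi(y_0)\otimes(\Hol\phi(y_n))^*\Big/\int\chi\,|\phi(y_n)|^2\,dy_1\cdots dy_n .
\]
Here $\chi\ge0$ is a fixed cutoff such that any two points of $X$ are joined by a broken geodesic on which $\chi>0$. A prescribed error in the curvature equation is produced using finitely many $\Psi_{l,j}$ without common zeros, because the weights of the spinors span the dual of the abelian Lie algebra. Both constructions are smooth in $y$ and linear in the error, so $\mathfrak r=0$ on $M$.

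Cut $\mathfrak r$ off outside the neighborhood, and include the perturbations $\p_0+u\,\mathfrak r(y)$, for $(y,u)\in\R^{m'}\times\R$, in the family. In the parametrized abelian moduli space $\mathbb M$, the fiber $M$ over the origin is homotopic into the graph of $Q$ at $u=1$. So $[M]=0$ in a compact subset of $\mathbb M$. Adding finitely many directions from $\mathcal P$, we make $\mathbb M$ regular on a neighborhood $U$ of this subset. In $H_c^m(U)$ the class $\pi^*\tau$ is Poincar\'e dual to $[M]$, so it is zero. Hence it is zero on $\mathbb M$, and on the piece, which maps properly to $\mathbb M$ over $P$.

Do this for the finitely many pieces concerned, adding the perturbations together. Then translate the whole family by a small generic element of $\mathcal P$, which makes the free points regular. Emptiness over a point persists by compactness, simultaneously for all pieces that were empty for $\p_0$. The compact null-homologies persist by regularity.

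\emph{Step 2. Stokes' theorem.}

Let $Y=\bar\M/S^1$, and let $F_-\subset Y$ be the union of the negligible pieces. By Step 1, $\pi^*\tau$ is the image of a class $\tilde\tau\in H_c^m(Y\setminus F_-)$. We may replace $P$ by a large open ball. Remove from $Y\setminus F_-$ a small neighborhood of each $F_i$, bounded by a smooth link $L_i$, and call the result $Y_0$.

The space $Y_0$ is the union of an oriented manifold of dimension $n=m+2\D-1$, with boundary $\bigsqcup L_i$, and a closed set. By Lemma \ref{compact}, this closed set is a finite union of manifolds of dimension at most $n-4$. So every class in $H_c^{n-1}(Y_0)$ comes from the manifold, and its integrals over the $L_i$ sum to zero.

Apply this to $\tilde\tau\,z\,t^j$, where $\deg z+2j=2\D-2$. On $L_i$ we have $\tilde\tau=\pi^*\tau$. So the integral over $L_i$ equals that of $zt^j$ over the link in a generic fiber of $\pi$. By the usual localization formula in an equivariant finite-dimensional reduction near $F_i$, this is $\int_{[F_i]}zt^{j+1}/e(\nu_i)$, up to a non-zero factor independent of $i$.
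\end{proof}

\section{Orthogonality of Basic Classes}\label{orth}

Fix $x_1,x_2\in\Sb$. Call $\xi\in H^2(X;\Z)$ \emph{large} if
\[
\xi\not\equiv0\bmod2,\qquad x_1-x_2+\xi\notin\Sb-\Sb,\qquad \xi^2>2|\xi x_j|+2x_j^2\quad(j=1,2).
\]
Large classes are Zariski dense. For such a $\xi$, use system (II) with $E=L_1\oplus L_2$, where $c_1(L_1)=x_1$ and $c_1(L_2)=x_1+\xi$. Choose $T$ so that $R_2$ has Chern roots $x_2-\xi$ and $x_2$. By \eqref{index},
\begin{equation}\label{dim2}
\D=x_1^2+x_2^2+\xi(x_1-x_2).
\end{equation}

\begin{lem}\label{twospinor}
The non-negligible pieces are among the pieces $F_e$ with $E_1\perp E_2$ and $c_1(E_1)=x_1+e$, where both $x_1+e$ and $x_2-e$ are basic. The piece $F_e$ lies in level $e^2-e\xi$, and $[F_e]=\pm[M_{x_1+e}]\times[M_{x_2-e}]$.
\end{lem}

\begin{proof}
The pieces $\{\Phi_2=0\}$ and $\{\Phi_1=0\}$ have expected dimensions at most $-\xi^2+2\xi x_1+2x_1^2$ and $-\xi^2-2\xi x_2+2x_2^2$. These are negative, so the two pieces are empty for a generic perturbation.

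On the other pieces the structure group is $U(1)^2$. The two spinors have weights $(1,0),(-2,-1)$ if $E_1\perp E_2$, and $(1,0),(-1,-2)$ if $E_1=E_2$. Deform the inner product on the Lie algebra to one in which the two weights are orthonormal. The moment map stays proper, since $|\mu|^2$ is a positive definite form in the moment maps of the two spinors. A solution with a vanishing spinor imposes three conditions on the self-dual perturbing forms, so a generic path of such forms avoids it.

At the end of the deformation the equations split into two Seiberg-Witten equations. In the first case the weights form a basis of the weight lattice, which gives the formula for $[F_e]$. Its level is $\frac14((\xi-2e)^2-\xi^2)=e^2-e\xi$.

In the second case the configuration space is a finite cover of the product, with the same rational homology. The two spin$^c$ classes differ by $x_1-x_2+\xi$. So they are not both basic, and the piece is negligible.
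\end{proof}

Away from the negligible pieces, both spinors are non-zero and $E_1+E_2=E$. So the sections $\Psi_{l,1}\wedge\Psi_{l',2}$ of $K=(\det E)^{-1}\otimes T$ do not all vanish. Listing countably many of them, with summable weights, gives a map to
\[
\{\text{connections on }K\}\times\bigl(L^2(K\otimes\ell^2)\setminus0\bigr)\big/\text{gauge}\ \simeq\ T^4\times\C P^\infty .
\]
This map is invariant under the circle. It is continuous on $\bar\M$, because the connection on $K$ does not bubble and the sections converge in $L^2$. On $F_e$, the bundle $K$ is the tensor product of the two line bundles carrying the spinors. So there are classes $z$ as in Proposition \ref{localize} restricting to any polynomial in $U\otimes1+1\otimes U$ and the $\theta_i\otimes1+1\otimes\theta_i$. Here $U$ and the $\theta_i$ are the generators of $H^*(T^4\times\C P^\infty)$.

\begin{lem}\label{vertex}
Every vertex $x$ of the convex hull of $\Sb$ is null.
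\end{lem}

\begin{proof}
Suppose that $d=x^2>0$, and take $x_1=x_2=x$. Then $\D=2d$, and only $F_0$ is non-negligible. Write
\[
[M_x]=\omega\times[\C P^m]+(\text{terms with smaller }m),\qquad 0\ne\omega\in H_r(T^4),
\]
where $r+2m=d$ and $r\in\{0,2,4\}$. Apply Proposition \ref{localize} with $z=(U\otimes1+1\otimes U)^{2m}$. This gives
\begin{equation}\label{segre}
\int_{\omega\times\omega}e(\nu)^{-1}=0\qquad\text{for all large }\xi .
\end{equation}

The bundle $\nu$ has two opposite weights. Let $\nu'$ be obtained by conjugating one of the two summands. Let $l_1,l_2$ be the mixed components of the first Chern classes of the Poincar\'e bundles for $L_1,L_2$. On the Picard torus, \eqref{index} gives
\[
\ch\nu'=\int_X\Bigl(-2e^{\xi+l_2-l_1}+e^{\xi+x+l_2}+e^{\xi-x+l_1+2l_2}\Bigr).
\]
The class $\ch_2\nu'$ is independent of $\xi$, and the higher components vanish. The class $c_1(\nu')$ is affine in $\xi$, with linear part
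\[
\tfrac12\int_X\xi\,\mathcal Q(l_1,l_2),\qquad \mathcal Q=-l_1^2+8l_1l_2+3l_2^2 .
\]
The quadratic form $\mathcal Q$ has determinant $\Delta\ne0$. We view $\xi$ as a $2$-form on $H^1(X;\R)$, so that this linear part is the $2$-form $\mathcal Q\otimes\xi$ on $T^4\times T^4$, up to sign.

Up to a non-zero factor, \eqref{segre} is the integral of $c(\nu')^{-1}$. This is a polynomial in $\xi$, whose part of degree $r$ is a non-zero multiple of $\int_{\omega\times\omega}(\mathcal Q\otimes\xi)^r$. That part does not vanish identically:
\begin{itemize}
\item for $r=0$ it is a non-zero constant;
\item for $r=4$ it is a non-zero multiple of $\Delta^2\operatorname{Pf}(\xi)^2$;
\item for $r=2$ and decomposable $\xi$ it is a non-zero multiple of $\Delta\,\xi(\omega)^2$, by expanding a $4\times4$ Pfaffian.
\end{itemize}
Since large classes are Zariski dense, this contradicts \eqref{segre}.
\end{proof}

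\begin{proof}[Proof of Theorem \ref{main2}]
We first show that every edge of the convex hull of $\Sb$ has a direction of non-negative square. Let $x_1$ be a vertex, let $x_2$ be the next point of $\Sb$ on an edge at $x_1$, and suppose that $e=x_2-x_1$ has $e^2<0$. Let $k$ be the divisibility of $e$. The form is even, so $e^2\le-2k^2<-k$.

The space $e^\perp$ contains positive classes, so there is a large $\xi$ with $\xi e=-k$. By \eqref{dim2} and Lemma \ref{vertex}, $\D=x_2^2+k$. The only pairs of basic classes with sum $x_1+x_2$ are $(x_1,x_2)$ and $(x_2,x_1)$. The second would lie in level $e^2+k<0$, so it does not occur.

Choose $z$ of degree $x_2^2<2\D$ that is non-zero on $[M_{x_2}]$. Proposition \ref{localize} gives $\SW_X(x_1)\int_{[M_{x_2}]}z=0$, a contradiction.

Vertices are null, so adjacent vertices $x,x'$ satisfy $xx'\le0$. For a vertex $x$ and any $y\in\Sb$, the vector $y-x$ is a non-negative combination of the edges at $x$. Hence $xy\le0$. Replacing $y$ by $-y$ gives $xy=0$, and the vertices span $B(X)$.
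\end{proof}

\section{Comparing Instanton Invariants}\label{inst}

Let $f:X\to X'$ be an orientation-preserving homeomorphism. We use it to identify bundles and homology classes on the two manifolds.

\begin{prop}\label{almostflat}
There is $\kappa_0\in(0,1)$, independent of the rank, such that
\[
\int_{[M(X,E)]}z=\int_{[M(X',E)]}z
\]
for every coprime $E$ with $\kappa(E)<\kappa_0$ and every tautological class $z$. The correspondence of orientations used here is compatible with direct sums of bundles.
\end{prop}

In this section connections are $PU(n)$ connections, and $\g$ is the adjoint bundle with the Hilbert-Schmidt norm. All constants are independent of $n$.

\begin{lem}\label{uniform}
Let $R\Subset R'\Subset R''$ be relatively compact domains in a Riemannian $4$-manifold. There are $\epsilon,C>0$ such that the following hold whenever $\|F_A\|_{L^2(R'')}+\|F_A^+\|_{L^q(R'')}\le\epsilon$.
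\begin{enumerate}
\item[\upshape(i)] The norm $\delta=\|F_A\|_{L^q(R')}$ is at most $C(\|F_A\|_{L^2(R'')}+\|F_A^+\|_{L^q(R'')})$.
\item[\upshape(ii)] If the closure of $R$ is connected and its loops are null-homotopic in $R'$, there is a trivialization over $R$ in which $\|A\|_{C^0}\le C\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
The construction of Coulomb gauges on balls \cite{U1}, and the elliptic estimate for $d^*+d^+$ that gives (i), use only two inputs. One is the linear Sobolev and elliptic estimates, which hold for Hilbert-space-valued forms with the scalar constants. The other is the inequality $|[a,b]|\le2|a||b|$. So the constants do not depend on $n$.

For (ii), cover by small balls. The transition functions between the Coulomb gauges have derivative $O(\delta)$. By the hypothesis on loops, constant changes of gauge bring those over $R$ within $O(\delta)$ of the identity. We then patch with the exponential map. For the bi-invariant metric on $PU(n)$, this map is a diffeomorphism on the unit ball, with bounds independent of $n$.
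\end{proof}

\begin{proof}[Proof of Proposition \ref{almostflat}]
\emph{Step 1. Stabilization.}
A homeomorphism whose Casson-Sullivan invariant in $H^3(X;\Z/2)$ vanishes is stably pseudo-isotopic to a diffeomorphism \cite[\S8.6]{FQ}. This invariant can be changed by the dual of any loop $\gamma$, by composing with a homeomorphism of $X\#S^2\times S^2$ supported in $\nu(\gamma)\#S^2\times S^2$. That homeomorphism is obtained by connected sum along a circle with a self-homeomorphism of $S^1\times S^3\#S^2\times S^2$; see \cite[\S\S2--3]{Ga}.

So there are $k$, a loop $\gamma$ of infinite order, and a diffeomorphism
\[
Z=X\#k(S^2\times S^2)\longrightarrow X'\#k(S^2\times S^2)
\]
with two properties. It induces $f$ on the summand $H_*(X)$. It also preserves the $\Z[\gamma^{\pm1}]$-span of the new spheres in $H_2(\tilde Z)$, where $\tilde Z$ is the universal cover.

Let $e_i,\bar e_i$ be the diagonal and anti-diagonal classes of the summands in the first decomposition, of squares $2$ and $-2$. Let $e_i'$ be the diagonal classes in the second. Then $e'=ea+\bar eb$ for $k\times k$ matrices $a,b$ over $\R[\gamma^{\pm1}]$. The equivariant intersection form gives
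\begin{equation}\label{ab}
a^*a-b^*b=1 .
\end{equation}
Changing the sign of $e'_1$ if necessary, we assume that $\det a(1)>0$. Represent these classes by closed forms $\omega_i,\bar\omega_i,\omega_i'$ on $\tilde Z$, each compactly supported in a lift of its summand.

\emph{Step 2. An augmented equation.}
Let $\omega$ be a compactly supported closed $2$-form on $\tilde Z$, and let $\xi$ lie in the fiber $\g_0$ over a base point. Extend $\xi$ over the support of $\omega$ by parallel transport along finitely many fixed families of paths, patched by a partition of unity. Let $W_A(\omega,\xi)$ be the push-forward to $Z$ of $\omega$ times this extension. It is bounded by $C|\xi|$. Let $a_A,b_A$ be the operators on $\g_0^k$ obtained by substituting the holonomy around $\gamma$ into $a,b$.

We define a path of linear maps $Q_A:\g_0^k\to\Omega^2(Z;\g)$ in three stages, starting from $Q_A\xi=\sum W_A(\omega_i',\xi_i)$.
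\begin{enumerate}
\item Move $\omega'$ linearly to the cohomologous forms $\omega a+\bar\omega b$.
\item Move linearly to $\sum W_A(\omega_i,(a_A\xi)_i)+\sum W_A(\bar\omega_i,(b_A\xi)_i)$.
\item Scale the second sum down to zero.
\end{enumerate}
Consider, along this path and along a compact path of metrics, the equation
\begin{equation}\label{aug}
F_A^+=(Q_A\xi)^+
\end{equation}
for pairs $(A,\xi)$ in the region $s:=\|F_A\|_{L^2}+|\xi|<\epsilon$. It has index $4n\kappa(E)$.

For a solution, Lemma \ref{uniform} gives $\delta\le Cs$. It also gives a trivialization with $|A|\le Cs$ over a fixed compact part of $\tilde Z$ that contains all the supports and paths involved. In this trivialization the extension of $\xi$ is constant up to $O(s|\xi|)$. So up to $O(s|\xi|^2)$, the integral $\int\tr(Q_A\xi\wedge Q_A\xi)$ is computed by the equivariant intersection form. The result is $2|\xi|^2$ in stages (1) and (2), and $2|a_A\xi|^2-2u^2|b_A\xi|^2$ with $0\le u\le1$ in stage (3). Also $\int dA\wedge\omega=0$ for closed $\omega$, by Stokes' theorem. Using \eqref{ab}, we get for small $\epsilon$
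\[
\int\tr(Q_A\xi\wedge Q_A\xi)\ge|\xi|^2,\qquad\Bigl|\int\tr(F_A\wedge Q_A\xi)\Bigr|\le Cs^3 .
\]

The form $\alpha=F_A-Q_A\xi$ is anti-self-dual, and $\int\tr F_A^2=-8\pi^2\kappa(E)$. Expanding $\int\tr\alpha^2$ gives
\[
\|\alpha\|_{L^2}^2+|\xi|^2\le8\pi^2\kappa(E)+Cs^3 .
\]
Hence $s^2\le C\kappa(E)$ once $\epsilon$ is small. Choose $\kappa_0$ so that this forces $s<\epsilon/2$. The solutions in our region then form a compact set, since the energy is too small for bubbling.

\emph{Step 3. Reducibles.}
Suppose a solution has a parallel summand. Its slope differs from that of $E$ by a rational class $y$, which is non-zero because $E$ is coprime. The class $y$ vanishes on the new spheres, by Lemma \ref{uniform}(ii).

Pair \eqref{aug} with the parallel projection onto the summand. This shows that $y+h$ is anti-self-dual for some $h$ in a $k$-dimensional positive subspace of $H^2(\#k(S^2\times S^2);\R)$. The subspace depends only on the parameter of the path. Since $b^+(Z)=k+3$, this is a condition of codimension three on the metric \cite[\S4.3]{DK}. An arbitrarily small change in the path of metrics avoids it for all $y$, without affecting the constants. So the tautological integrals over the solutions of \eqref{aug} are constant along the path.

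\emph{Step 4. The two ends.}
By \eqref{ab}, $a_A$ is invertible for every value of the holonomy. The group $PU(n)$ is connected and $\det a(1)>0$, so $\det a_A>0$. After the orientation-preserving substitution $\xi\mapsto a_A\xi$, the equation at the final end is therefore the one defined by $\sum W_A(\omega_i,\xi_i)$.

At this end move each base point into its own summand, and shrink the connected sum necks. The estimate of Step 2 remains uniform. Indeed, the $L^2$ norm of a $2$-form is conformally invariant, and Lemma \ref{uniform} is now needed only on fixed simply connected domains in the summands.

On $S^2\times S^2$ the only limiting solution is the trivial connection with $\xi_i=0$. It is a regular solution of the augmented equation, because $\omega_i$ pairs non-trivially with the self-dual harmonic form. Its stabilizer absorbs the gluing parameter. Make $M(X,E)$ regular by a small holonomy perturbation supported away from the necks \cite{K}. The unobstructed connected sum theorem \cite[\S\S7.2--7.3]{DK} then identifies the solutions, for small necks, with $M(X,E)$. The identification respects tautological classes. In the same way the initial end gives $M(X',E)$.

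Finally we compare orientations. Excision identifies the determinant line on $Z$, tensored with $\det\g_0^k$, with the one on $X$ and with the one on $X'$. These identifications are defined over the entire spaces of connections, and equally for unitary connections. At a direct sum they preserve the diagonal blocks and are complex linear on the off-diagonal block. So they are compatible with direct sums.
\end{proof}

\section{Counting Monopoles of Large Rank}\label{large}

\subsection{The Relation}
Let $x_0,v,a\in H^2(X;\Z)$ be null classes, with $v$ orthogonal to $x_0$ and to $B(X)$. For a large prime $p$, use system (I) with the bundle $E$ of rank $N=p+1$ defined by
\[
c_1(E)=x_0+a+pv,\qquad\ch_2(E)=va .
\]
Assume that $E$ is coprime. For a null class $x$ orthogonal to $v$, write $E=L_x\oplus E_x$ with $L_x$ a line bundle of class $x$. Direct computation with \eqref{index} gives
\begin{equation}\label{numbers}
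\kappa(E)=\frac{a(x_0-v)}{N},\qquad\kappa(E_x)=\frac{a(x_0-x)-x_0x}{p},\qquad\D=a(2x_0-v).
\end{equation}

When $E_\Phi$ is a line, the equations on it are the Seiberg-Witten equations, perturbed by $\frac1NF^+_{\det E}$ and by $\p$. Now $\slope(E)\to v$ as $p\to\infty$. So for large $p$ and small generic $\p_0\in\mathcal P$, any class $x$ that admits a solution has $x^2\ge0$ and bounded self-dual part. It therefore lies in a finite set $\Sigma\supset\Sb$, which depends only on the metric and on $v$, and not on $a$ or $p$.

\begin{prop}\label{relation}
Suppose that $\D>0$ and $x_0+a\notin\Sigma$. For sufficiently large $p$ with $E$ coprime,
\[
J+\sum_{x\in\Sb}\SW_X(x)\,I_x=0 .
\]
Here $J$ and $I_x$ are integrals of tautological classes over $[M(E)]$ and $[M(E_x)]$. The integrands depend only on the cohomology ring of $X$ and on $x_0,v,a,p,x$. If $\kappa(E_x)=0$, then $I_x$ is a non-zero multiple of the signed count of $M(E_x)$.
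\end{prop}

The main point is to dispose of the pieces on which the spinor generates a subbundle of higher rank. Zentner \cite{Z2} observed that the corresponding $U(r)$ monopole spaces can be made empty when $r>1$. We need to achieve this by a perturbation defined on the whole moduli space.

\begin{lem}\label{higher}
Suppose that, for the perturbation $\p_0$, the piece $F_\sigma$ has no point at which $E_\Phi$ is a line. Then $F_\sigma$ is negligible.
\end{lem}

\begin{proof}
Choose a harmonic self-dual form $\omega\ne0$ such that no non-zero multiple of $\omega$ is the self-dual part of a rational class. Let $G=\sum_i c_i\Psi_{l_i,1}\Psi_{l_i,1}^*$, where the $l_i$ are dense and $c_i>0$ decreases rapidly. At every point, $G$ has image $E_\Phi$.

When $E_\Phi$ has rank at least two, define
\[
h=G(G+\lambda)^{-1},
\]
where the positive function $\lambda$ is determined pointwise by $\tr h=3/2$. Then $0\le h\le1$, and $h$ is supported in $E_\Phi$. Let $\beta=\beta_0(\epsilon^{-1}\int_X\tr\Lambda^2G)$, where $\beta_0$ is a cutoff with values in $[0,1]$, equal to $0$ near $0$ and to $1$ on $[1,\infty)$. Adding $R\beta\,\omega\otimes\pi_\g h$ to $\p_0''$ gives an admissible perturbation, which agrees with $\p_0$ when $E_\Phi$ has rank at most one. We show that $F_\sigma$ is then empty, if $R$ is large and $\epsilon$ is small.

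First suppose that a point of $F_\sigma$ has $\beta=1$. Put $u=\|\,|\Phi|^2\|_{L^2}$. The operator norm of $\pi_\g h$ is at most $1$. So the Weitzenb\"ock formula and \eqref{muineq} give
\[
(1-1/N)\,u\le R\|\omega\|_{L^2}+C .
\]
Next take the trace of the curvature equation on $E_\Phi^\perp$ and integrate against $\omega$. The curvature term depends only on $\sigma$. Hence $\int\langle\tr\hat\mu,\omega\rangle+\frac32R\|\omega\|_{L^2}^2$ is bounded, and by \eqref{muineq}
\[
\tfrac32R\|\omega\|_{L^2}\le u+C .
\]
The constants do not depend on $R$ or $\epsilon$. Since $N\ge4$, the two inequalities are incompatible for large $R$. Fix such an $R$.

Now suppose that for a sequence $\epsilon_i\to0$ there are points of $F_\sigma$ with $\beta_i<1$. At these points $E_{\Phi_i}$ has rank at least two. The bounds in Lemma \ref{compact} use only (a), so we may pass to a weak Uhlenbeck limit $(A,\Phi)$, with $\beta_i\to\beta_\infty$. In the limit $\Lambda^2G=0$, so $E_\Phi$ has rank at most one. The limit of the $E_{\Phi_i}$ is thus $E_\Phi\oplus E''$, with $E''$ non-zero and parallel.

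If $\Phi=0$, the trace of $h_i$ on $E''$ tends to $3/2$. If $E_\Phi$ is a line, then $\lambda_i\to0$ and $h_i$ tends to the identity on that line, so the trace on $E''$ tends to $1/2$. In both cases the convergence is pointwise away from the bubbles.

Compare the traces of the curvature equation on $E''$ and on the limit of the $E_{\Phi_i}^\perp$. We find that $(\slope(E'')-\sigma)^+$ is a positive multiple of $\beta_\infty\omega$. By the choice of $\omega$ and of the metric, $\beta_\infty=0$ and $\slope(E'')=\sigma$. If $\Phi=0$, this contradicts coprimality. Otherwise the limit is a point of $F_\sigma$ for the perturbation $\p_0$ at which $E_\Phi$ is a line, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Proposition \ref{relation}]
Take $p$ so large that no element of $\Sigma$ is congruent to $x_0+a$ modulo $p$, and that $\kappa(E)<1$ and $\kappa(E_x)<1$ for all $x\in\Sb$.

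If $E_\Phi$ is a line of class $x$ at a point of $F_\sigma$, then $p\sigma=c_1(E)-x$. So if $p\sigma$ is not integral, $F_\sigma$ has no such point. If $\sigma$ is integral, then $x\equiv x_0+a\bmod p$, so there is no such point for $\p_0$. In both cases $F_\sigma$ is negligible by Lemma \ref{higher}.

In the remaining case $\sigma$ has order exactly $p$ modulo integral classes, which forces $E_\Phi^\perp$ to have rank $p$. The piece is then abelian, with class $x=c_1(E)-p\sigma$. It is negligible unless $x\in\Sb$.

For $x\in\Sb$ we have $x^2=0$ by Theorem \ref{main2}. The bundle $E_x$ is coprime, and $\kappa(E_x)<1$. Hence the piece lies in level $0$, and it fibers over $M_x$ with fiber $M(E_x)$. Its fundamental class is $\SW_X(x)[M(E_x)]$. Here $M(E_x)$ is oriented by the direct sum rule, from a homology orientation of $X$ and the orientation of $M(E)$. Similarly $F_{\rm asd}=M(E)$ lies in level $0$.

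Apply Proposition \ref{localize} with $z=1$. The normal bundle of $M(E)$ is the index of $D$ on $E$. The normal bundle of $M(E_x)$ is the sum of the indices of $D$ on $E_x$ and of $d^*+d^+$ on $\Hom(L_x,E_x)$. By \eqref{index} their Chern classes are tautological, with coefficients as stated. If $\kappa(E_x)=0$, then $M(E_x)$ has dimension zero and $e(\nu)^{-1}$ is a non-zero constant.
\end{proof}

\subsection{Flat Connections}
The next lemma extends to odd primes the symmetry argument used in rank two in \cite{RS}.

\begin{lem}\label{flat}
Let $p$ be an odd prime not dividing the determinant of $X$. Let $E_0$ have rank $p$ and $\kappa(E_0)=0$, and suppose that $c_1(E_0)\equiv a\bmod p$ for a primitive null class $a$. Then the signed count of $M(E_0)$ is non-zero.
\end{lem}

\begin{proof}
Choose a basis $e_1,\dots,e_4$ of $\Gamma=H^1(X;\Z/p)$ with $a\equiv e_1e_2$. Put $\Gamma_1=\langle e_1,e_2\rangle$ and $\Gamma_2=\langle e_3,e_4\rangle$. The group $\Gamma$ acts on irreducible connections by tensoring with flat line bundles. It has odd order, so it preserves orientations.

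Suppose $\chi\ne0$ fixes $[A]$. A parallel isomorphism $E_0\otimes\chi\cong E_0$ has eigenlines that are cyclically permuted by the holonomy. So $E_0$ is the direct image of a line bundle on the $p$-fold cover defined by $\chi$. Then $c_1(E_0)$ is a transfer, and $\chi\cup a=0$ modulo $p$. Thus $\chi\in\Gamma_1$. In particular $\Gamma_2$ acts freely, and we pass to the quotient by $\Gamma_2$.

If $[A]$ is fixed by all of $\Gamma_1$, then $\End E_0\cong\bigoplus_{\chi\in\Gamma_1}\chi$ as a bundle with connection. So $A$ is projectively flat, and its holonomy is an irreducible projective representation of $(\Z/p)^2$, pulled back by $(e_1,e_2)$. There is exactly one such representation with obstruction class $a$, the Heisenberg representation. Its lifts to $E_0$ form one $\Gamma$-orbit. So $\Gamma_1$ has exactly one fixed point in the quotient.

At that point $\Gamma_1$ acts on each summand $\chi\ne0$ by a non-trivial character. Hence it has no invariant vectors in the deformation complex $H^1\to H^2$. By the localization theorem for $\Gamma_1$, applied in a finite-dimensional reduction, the count in the quotient is congruent to $e(H^2)/e(H^1)$ modulo $p$. This is a unit in the localization of $H^*(B\Gamma_1;\Z/p)$, so the count is non-zero.
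\end{proof}

\subsection{Proofs of the Main Results}

\begin{proof}[Proof of Theorem \ref{main3}]
Identify the cohomology of $X$ and $X'$ by $f$. Choose homology orientations that correspond under the comparison in Proposition \ref{almostflat}. Suppose that $\delta=\SW_X-\SW_{X'}$ is non-zero.

The subspaces $B=B(X)$ and $B'=B(X')$ are isotropic by Theorem \ref{main2}. We claim that some primitive null class $v_0$ is orthogonal to both. If the pairing between $B$ and $B'$ is not perfect, take $v_0$ in one of its kernels. If it is perfect, then $B\oplus B'$ is a hyperbolic subspace, which is proper by hypothesis. Its orthogonal complement is then hyperbolic and non-zero, and we take $v_0$ there.

Choose a real null class $a_0$ that takes distinct values on $\supp\delta$ and has $a_0v_0\ne0$. Let $x_0\in\supp\delta$ minimize $a_0x$. Choose an integer $m$ such that $a_0(2x_0-v)>0$ for both $v=mv_0$ and $v=(m+1)v_0$. Let $\Sigma$ be the union of the finite sets for these two classes and for both manifolds.

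Next choose a primitive integral null class $a$, of large norm and with direction close to $a_0$, such that for both choices of $v$
\[
a(2x_0-v)>0,\qquad x_0+a\notin\Sigma,\qquad a(x_0-x)-x_0x<0\quad\text{for }x\in\supp\delta\setminus\{x_0\}.
\]
For one of the two choices of $v$, the class $x_0+a-v$ has odd divisibility. Fix this $v$, and let $p$ be a large prime congruent to $1$ modulo that divisibility. Since $c_1(E)\equiv x_0+a-v\bmod N$, the bundle $E$ is coprime.

By \eqref{numbers}, for large $p$ the numbers $\kappa(E)$ and $\kappa(E_x)$ are less than $\kappa_0$, for all $x$ that are basic on either manifold. By Proposition \ref{almostflat}, the numbers $J$ and $I_x$ are the same on $X$ and $X'$. Subtracting the two relations of Proposition \ref{relation} gives
\[
\sum_x\delta(x)\,I_x=0 .
\]
For $x\in\supp\delta$ other than $x_0$ we have $\kappa(E_x)<0$, so $I_x=0$. On the other hand $\kappa(E_{x_0})=0$ and $c_1(E_{x_0})\equiv a\bmod p$, so $I_{x_0}\ne0$ by Lemma \ref{flat}. Hence $\delta(x_0)=0$, a contradiction.
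\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
A closed $4$-manifold homotopy equivalent to $T^4$ is homeomorphic to it \cite[\S11.5]{FQ}. The homeomorphism may be taken to preserve orientation, since $T^4$ has an orientation-reversing diffeomorphism. The only basic class of $T^4$ is $0$, with invariant $\pm1$. So $B(T^4)=0$, and Theorems \ref{main2} and \ref{main3} apply.
\end{proof}

\section{Examples}\label{app}

\begin{exm}
Let $Y_K$ be obtained from $T^3$ by replacing a neighborhood of a coordinate circle with the exterior of a knot $K$, so that the longitude of $K$ is glued to the meridian of the circle. Then $S^1\times Y_K$ is a knot surgery on $T^4$ in the sense of \cite{FS}. Its basic classes are multiples of one null class, and its invariants are the coefficients of the Alexander polynomial $\Delta_K$ \cite{MT}.

By Theorem \ref{main3}, the same holds for every smooth structure on this topological manifold. So the adjunction inequalities of the product structure hold in all of its smooth structures. By Taubes' theorems \cite{T1,T2}, none of these structures is symplectic unless $\Delta_K$ is monic. For the unknot, we find that a symplectic manifold homotopy equivalent to $T^4$ has $c_1=0$.
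\end{exm}

\begin{exm}
Let $M$ be a smooth homology $T^2\times D^2$ with boundary $T^3$. An example is the exterior of a torus carrying the first homology of a homology $S^1\times S^3$, as in the fiber sums of \cite{Ma}. Let $T_0$ be a punctured torus, and form
\[
\hat M=M\cup(T^2\times T_0),
\]
gluing $\partial T_0$ to the curve that is null-homologous in $M$. There is a homology equivalence $\hat M\to T^4$, so $\hat M$ is a spin homology torus of determinant $\pm1$.

The square-zero tori in $T^2\times T_0$ span a subspace of dimension five. By the adjunction inequality, $\dim B(\hat M)\le1$. So $\SW_{\hat M}$ is a Laurent polynomial in one variable, which we call the Seiberg-Witten polynomial of $M$. By Theorem \ref{main3} it depends, up to sign, only on the homeomorphism type of $M$ relative to its boundary. It equals $\pm1$ for every smooth structure on $T^2\times D^2$, and $\pm\Delta_K$ for every smooth structure on $S^1\times(S^3\setminus\nu(K))$.
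\end{exm}

\begin{rem}
The hypothesis of Theorem \ref{main3} is used only to find the class $v$. If $B(X)$ and $B(X')$ are complementary Lagrangians, there is no such class. The bundles $E_x$ then cannot all have small instanton number on both manifolds, and the argument gives no conclusion.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Ba} D. Baraglia, \emph{The mod 2 Seiberg-Witten invariants of spin structures and families of spin structures}, arXiv:2303.06883.

\bibitem{Br} R. Brussee, \emph{The canonical class and the $C^\infty$ properties of K\"ahler surfaces}, New York J. Math. 2 (1996).

\bibitem{CGM} A. Connes, M. Gromov and H. Moscovici, \emph{Conjecture de Novikov et fibr\'es presque plats}, C. R. Acad. Sci. Paris 310 (1990).

\bibitem{D} S. Donaldson, \emph{The orientation of Yang-Mills moduli spaces and 4-manifold topology}, J. Differential Geom. 26 (1987).

\bibitem{DK} S. Donaldson and P. Kronheimer, \emph{The Geometry of Four-Manifolds}, Oxford University Press, 1990.

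\bibitem{FL} P. Feehan and T. Leness, \emph{$PU(2)$ monopoles and links of top-level Seiberg-Witten moduli spaces}, J. Reine Angew. Math. 538 (2001).

\bibitem{FS} R. Fintushel and R. Stern, \emph{Knots, links, and 4-manifolds}, Invent. Math. 134 (1998).

\bibitem{FQ} M. Freedman and F. Quinn, \emph{Topology of 4-Manifolds}, Princeton University Press, 1990.

\bibitem{Ga} D. Galvin, \emph{The Casson-Sullivan invariant for homeomorphisms of 4-manifolds}, arXiv:2405.07928.

\bibitem{HS} M. Hilsum and G. Skandalis, \emph{Invariance par homotopie de la signature \`a coefficients dans un fibr\'e presque plat}, J. Reine Angew. Math. 423 (1992).

\bibitem{K} P. Kronheimer, \emph{Four-manifold invariants from higher-rank bundles}, J. Differential Geom. 70 (2005).

\bibitem{Lim} Y. Lim, \emph{The equivalence of Seiberg-Witten and Casson invariants for homology 3-spheres}, Math. Res. Lett. 6 (1999).

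\bibitem{LM} F. Lin and M. Miller Eismeier, \emph{On integral rigidity in Seiberg-Witten theory}, arXiv:2409.17884.

\bibitem{Ma} L. Ma, \emph{Fiber sum formulae for the Casson-Seiberg-Witten invariant of integral homology $S^1\times S^3$}, arXiv preprint, 2019.

\bibitem{MM} M. Mari\~no and G. Moore, \emph{The Donaldson-Witten function for gauge groups of rank larger than one}, Comm. Math. Phys. 199 (1998).

\bibitem{MT} G. Meng and C. Taubes, \emph{$\underline{SW}$ = Milnor torsion}, Math. Res. Lett. 3 (1996).

\bibitem{Mo} T. Mochizuki, \emph{Donaldson Type Invariants for Algebraic Surfaces}, Lecture Notes in Math. 1972, Springer, 2009.

\bibitem{MRS} T. Mrowka, D. Ruberman and N. Saveliev, \emph{Seiberg-Witten equations, end-periodic Dirac operators, and a lift of Rohlin's invariant}, J. Differential Geom. 88 (2011).

\bibitem{OT} C. Okonek and A. Teleman, \emph{Quaternionic monopoles}, Comm. Math. Phys. 180 (1996).

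\bibitem{PT} V. Pidstrigach and A. Tyurin, \emph{Localisation of the Donaldson's invariants along Seiberg-Witten classes}, arXiv:dg-ga/9507004.

\bibitem{RS} D. Ruberman and N. Saveliev, \emph{Rohlin's invariant and gauge theory III. Homology 4-tori}, Geom. Topol. 9 (2005).

\bibitem{RSt} D. Ruberman and S. Strle, \emph{Mod 2 Seiberg-Witten invariants of homology tori}, Math. Res. Lett. 7 (2000).

\bibitem{ST} \emph{The Seiberg-Witten simple type conjecture}, arXiv:2612.19395.

\bibitem{T1} C. Taubes, \emph{The Seiberg-Witten invariants and symplectic forms}, Math. Res. Lett. 1 (1994).

\bibitem{T2} C. Taubes, \emph{More constraints on symplectic forms from Seiberg-Witten invariants}, Math. Res. Lett. 2 (1995).

\bibitem{U1} K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. 83 (1982).

\bibitem{U2} K. Uhlenbeck, \emph{The Chern classes of Sobolev connections}, Comm. Math. Phys. 101 (1985).

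\bibitem{Z1} R. Zentner, \emph{On higher rank instantons and the monopole cobordism program}, arXiv:0911.5146.

\bibitem{Z2} R. Zentner, \emph{What to expect from $U(n)$ Seiberg-Witten monopoles for $n>1$}, arXiv:0803.0023.

\end{thebibliography}
\end{document}
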